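\documentclass[10pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\boldsymbol A}
\newcommand{\bF}{\boldsymbol F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\rr}{\mathfrak r}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Superradiant Instability of Massive Vector Fields\\ on Rotating Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\mathcal M$ be the exterior of a stationary, axisymmetric, asymptotically flat black hole, with positive mass, a non-degenerate horizon and a purely azimuthal shift. We show that if the horizon rotates, however slowly, then for \emph{every} field mass $\mu>0$ the Proca equation on $\mathcal M$ has infinitely many exponentially growing modes of finite energy. There is one for each sufficiently large co-rotating azimuthal number. The proof uses no separation of variables, no field equation for the metric and no smallness assumption. In particular, a subextremal Kerr or Kerr--Newman black hole is linearly stable against a massive vector field if and only if it does not rotate.
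\end{abstract}

\section*{\large Introduction}

A rotating absorber amplifies waves of sufficiently low frequency \cite{Ze}, and a rotating black hole is such an absorber. If the amplified waves are sent back, one expects an exponential instability, the ``black hole bomb'' of Press and Teukolsky \cite{PT}. It was soon argued that no mirror is needed for a field of positive mass, because gravity itself binds the field to the hole \cite{DDR,ZE,De}. Massless fields on Kerr, in contrast, have no growing modes \cite{Wh,PV}.

Here we address this question for a massive \emph{vector} field, that is, for a one-form $\bA$ obeying the Proca equation
\[
\nabla^a\bF_{ab}=\mu^2\bA_b\,,\qquad \bF=d\bA\,,\qquad \mu>0\,.
\]
The predicted instability is much faster than for scalars, and it underlies the astrophysical bounds on the mass of the photon and of dark photons \cite{BCP}. On the Kerr metric there is ample evidence for it. Pani \emph{et al.} \cite{Pa} found it by a slow-rotation expansion, Baryakhtar, Lasenby and Teo \cite{BLT} by matched asymptotics for small $\mu$, and East and Pretorius \cite{EP} by simulation. Later, Frolov \emph{et al.} \cite{FKKS} separated the equation, and the resulting eigenvalue problem was solved numerically there and by Dolan \cite{Do}. These results are formal or numerical. To our knowledge, the existence of a growing Proca field had not been proved for any Kerr black hole or any mass.

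The closest rigorous work concerns scalar fields. Shlapentokh-Rothman \cite{SR} constructed growing Klein--Gordon modes on every rotating subextremal Kerr black hole, for an open family of masses. His method, a perturbation of real modes of the separated equation, was adapted by Dold \cite{Dold} to Kerr--anti-de Sitter. Moschidis \cite{Mo1} obtained growing modes for specially designed potentials and deformations of Kerr. For general metrics there are arguments based on negative energy, due to Friedman \cite{Fr} and Moschidis \cite{Mo2} when there is no horizon, and to Green \emph{et al.} \cite{GHIW} in the anti-de Sitter case. They do not produce exponential growth.

We prove the Proca instability for all masses, on the whole class of black holes described by conditions (A1)--(A3) below. This class contains all rotating subextremal Kerr and Kerr--Newman metrics. If $M$ is the mass of the spacetime, then for every large co-rotating $m$ we find a solution of finite energy, proportional to $e^{-i\omega_mt+im\varphi}$, with
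\[
\Re\omega_m=\mu-\frac{M^2\mu^3}{2m^2}+O(m^{-3})\,,\qquad \Im\omega_m>0
\]
(Theorem \ref{th:main}). Consequently, there are smooth, compactly supported data whose energy grows exponentially (Corollary \ref{cor}).

Our guiding idea is taken from the work of Galdi and Mazzone \cite{GM} on a top filled with a viscous liquid. They find an unstable eigenvalue without computing it \cite[Lemma 3.3, Proposition 3.4, Theorem 4.3]{GM}. A combination of energy and angular momentum is dissipated by one part of the system only, the liquid. No oscillation escapes this dissipation. Hence the absence of growth is contradictory as soon as the functional takes negative values. For us the horizon plays the part of the liquid, and the functional is the energy in the frame rotating with the horizon. It is negative on fields that follow distant circular orbits.

Two difficulties are new. First, the spectrum is not discrete, and the functional is also negative on waves that escape to infinity. We therefore localize the argument in frequency, and replace the study of limit sets by the maximum principle (Theorem \ref{th:abs}). The comparison with a self-adjoint reference problem that this requires is borrowed from the theory of resonances \cite{HS,TZ}. Second, we need to know quantitatively that no field escapes absorption. Using the red-shift effect \cite{DR} and Carleman estimates in the manner of \cite{LR,Bu,CV}, we show that the dissipation controls the field near the hole up to a factor $e^{Cm}$, whatever the geometry there (Proposition \ref{pr:obs}). This loss is affordable, because the orbits recede as $m\to\infty$ and the centrifugal barrier in front of them supplies a factor $m^{-cm}$.

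Section 1 describes the spacetimes and writes the Proca equation as an evolution problem. Section 2 contains the abstract instability criterion. The next three sections provide what is needed to apply it: Section 3 deals with the horizon, Section 4 with the spectrum of the reference operator, and Section 5 with the barrier. The main results are stated and proved in Section 6.

\section{\large Setting of the Problem and First Consequences}

Let $\overline\Sigma$ be a connected, oriented three-manifold with interior $\Sigma$ and compact, connected boundary. On $\mathcal M=\R\times\Sigma$ we consider the metric
\begin{equation}\label{g}
g=-N^2dt^2+\gamma_{ij}(dx^i-\Omega\Phi^idt)(dx^j-\Omega\Phi^jdt)
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A1)] The Riemannian metric $\gamma$ and the functions $N,\Omega$ are smooth on $\overline\Sigma$, and invariant under a circle action with generator $\Phi$. Moreover, $N>0$ in $\Sigma$.
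\item[(A2)] Let $\rho$ be the distance to $\partial\Sigma$. Near $\partial\Sigma$, the function $N/\rho$ is smooth and positive up to the boundary, and $\Omega=\Omega_H+O(\rho^2)$ for a constant $\Omega_H\ne0$.
\item[(A3)] Outside a compact set, $\overline\Sigma$ is the region $\{r=|x|>R_0\}$ of $\R^3$. There $\Phi=\partial_\varphi$ is the rotation about the $x^3$-axis and, for some $M>0$,
\[
\gamma_{ij}=\delta_{ij}+O(r^{-1}),\qquad N=1-M/r+O(r^{-2}),\qquad \Omega=O(r^{-3}),
\]
where each derivative of a remainder gains a factor $r^{-1}$.
\end{itemize}
Condition (A2) says that the horizon is non-degenerate and rotates with angular velocity $\Omega_H$. Reversing $\Phi$ if necessary, we take $\Omega_H>0$. The unit normal to the slices and the co-rotating Killing field are
\[
n=N^{-1}(\partial_t+\Omega\Phi),\qquad K=\partial_t+\Omega_H\Phi .
\]

For example, the Kerr--Newman metric has the form \eqref{g} with
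\[
\gamma=\frac{\varrho^2}{\Delta_r}dr^2+\varrho^2d\theta^2+\frac{\Xi\sin^2\theta}{\varrho^2}d\varphi^2,\qquad N^2=\frac{\varrho^2\Delta_r}{\Xi},\qquad \Omega=\frac{a(r^2+a^2-\Delta_r)}{\Xi},
\]
where $\varrho^2=r^2+a^2\cos^2\theta$, $\Delta_r=r^2-2Mr+a^2+Q^2$ and $\Xi=(r^2+a^2)^2-a^2\Delta_r\sin^2\theta$. If $a^2+Q^2<M^2$, the larger root $r_+$ of $\Delta_r$ is simple. With $\sqrt{r-r_+}$ as boundary coordinate, (A1)--(A3) then hold whenever $a\neq0$, and $\Omega_H=a/(r_+^2+a^2)$.

Let $\bA$ be a complex solution of
\begin{equation}\label{proca}
\nabla^a\bF_{ab}=\mu^2\bA_b,\qquad \bF=d\bA .
\end{equation}
Put $\phi=\bA(n)$, let $A$ and $E$ be the restrictions of $\bA$ and $\bF(n,\cdot)$ to the slices, and set $B=\curl A$. Vectors and one-forms are identified through $\gamma$. Since \eqref{proca} implies $\nabla^a\bA_a=0$, it is equivalent to the system
\begin{equation}\label{ev}
\begin{aligned}
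\mathcal L\phi&=\diver(NA), & \mathcal LA&=d(N\phi)+NE,\\
\mathcal LE&=-\curl(NB)-\mu^2NA,\qquad & \mathcal LB&=\curl(NE)
\end{aligned}
\end{equation}
for $U=(\phi,A,E,B)$, together with the constraints
\begin{equation}\label{con}
\mathcal CU:=\big(\mu(B-\curl A),\ \diver E+\mu^2\phi,\ \diver B\big)=0 .
\end{equation}
Here $\mathcal L=\partial_t+L_{\Omega\Phi}$, and the Lie derivative treats $A$ as a one-form and $E,B$ as vectors. We fix an integer $m\geq1$ and consider fields with $L_\Phi U=imU$. For these,
\begin{equation}\label{lie}
L_{\Omega\Phi}U=im\Omega U+\mathcal AU,
\end{equation}
where $\mathcal A$ is of order zero, independent of $m$, and linear in $d\Omega\otimes\Phi$.

The energy--momentum tensor
\[
T_{ab}=\Re\big(\bF_{ac}\overline{\bF}_b{}^c+\mu^2\bA_a\overline{\bA}_b\big)-g_{ab}\big(\tfrac14\bF_{cd}\overline{\bF}{}^{cd}+\tfrac12\mu^2\bA_c\overline{\bA}{}^c\big)
\]
is divergence free and satisfies the dominant energy condition. With $dv$ the volume element of $\gamma$, we write
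\[
|U|^2:=T(n,n)=\tfrac12\big(\mu^2|\phi|^2+\mu^2|A|^2+|E|^2+|B|^2\big),\qquad \|U\|_S^2:=\int_SN|U|^2dv,
\]
and call $\|U\|^2:=\|U\|^2_\Sigma$ the energy. For a stationary vector field $Y$ and an axisymmetric function $\chi$ on $\Sigma$, the divergence theorem gives
\begin{equation}\label{id}
\frac d{dt}\int\chi\,T(n,Y)\,dv+\int N\big(\chi\,T^{ab}\nabla_aY_b+T(Y,\nabla\chi)\big)dv=0,
\end{equation}
provided $\chi$ or $U$ has compact support in $\Sigma$. For $Y=Nn$ we have $T^{ab}\nabla_aY_b=T(\nabla\Omega,\Phi)$, so that
\begin{equation}\label{en}
\Big|\frac d{dt}\|U\|^2\Big|\le C\int|\Phi||d\Omega|\,N|U|^2dv .
\end{equation}
By (A2) and (A3), the weight $|\Phi||d\Omega|$ tends to zero both at $\partial\Sigma$ and at infinity.

Along causal curves, $|d\rho/dt|\le C\rho$ near $\partial\Sigma$ and $|dr/dt|\le C$ near infinity. Thus the slices are Cauchy surfaces. Smooth, compactly supported data satisfying \eqref{con} therefore launch a unique smooth global solution, compactly supported on every slice \cite{Fu,SS}. Let $X_m$ be the completion in the norm $\|\cdot\|$ of the space of such data with $L_\Phi U=imU$. By \eqref{en}, the evolution extends to a strongly continuous group $e^{-itG}$ on $X_m$. The smooth, compactly supported data are dense and invariant, and so they form a core for $G$. We use the same letter $G$ for the first-order differential expression defined by \eqref{ev}. A \emph{growing mode} is an eigenvector of $G$ whose eigenvalue has positive imaginary part.

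\begin{lemma}\label{le:fred}
We have ${\sf D}(G)\subset H^1_{\rm loc}(\Sigma)$ continuously. For $\Im\omega>0$ the operator $G-\omega$ is Fredholm of index $0$, and the spectrum of $G$ in this half-plane consists of isolated eigenvalues of finite algebraic multiplicity.
\end{lemma}

\begin{proof}
Equations \eqref{ev}--\eqref{lie} express $d\phi$, and the divergence and curl of $A$, $E$ and $B$, algebraically in terms of $U$ and $GU$. This gives the first claim. By \eqref{en}, $|\Im\langle GU,U\rangle|\le C\int|\Phi||d\Omega|N|U|^2dv$ on the core, and hence on ${\sf D}(G)$. Given $\omega$ with $\Im\omega>0$, there is thus a compact set $S\subset\Sigma$ such that
\[
\tfrac12\Im\omega\,\|U\|^2\le\|(G-\omega)U\|\,\|U\|+C\|U\|_S^2 .
\]
The map ${\sf D}(G)\to L^2(S)$ is compact, so $G-\omega$ has closed range and finite-dimensional kernel. It is invertible when $\Im\omega$ is large. The conclusion follows from the stability theorems for semi-Fredholm operators \cite[Chapter IV, \S5]{Ka}.
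\end{proof}

The same ellipticity shows that $U$ is smooth on any open set where $(G-\omega)U=0$. On such a set $e^{-i\omega t}U$ is a classical solution of \eqref{proca}, and \eqref{id} holds with $d/dt$ replaced by $2\Im\omega$.

\section{\large An Instability Criterion for an Abstract Evolution Problem}

In this section we show that an operator which is close to a self-adjoint one, and which gains energy through its dissipation, has an eigenvalue in the upper half-plane.

Let $G$ be a closed operator in a complex Hilbert space $X$, and let $\tilde G$ be self-adjoint in a second Hilbert space $\tilde X$. Inner products are linear in the first argument. Let $\Pi:X\to\tilde X$ be bounded, with $\Pi\,{\sf D}(G)\subset{\sf D}(\tilde G)$, and put
\[
\E:=\tilde G\Pi-\Pi G .
\]
Fix $W\in X$ with $\|\Pi W\|=1$. Let $\lambda_0$ be an eigenvalue of $\tilde G$, and suppose that the projection of $\Pi W$ onto its eigenspace has squared norm $p>0$. For some $\delta>0$ set
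\[
\mathbb D=\{\omega\in\mathbb C:\ |\omega-\lambda_0|\le\delta,\ \Im\omega>0\}.
\]
We call $(U,\omega)$ a \emph{response} if $\omega\in\mathbb D$ and $(G-\omega)U=W$. Our hypotheses are the following.
\begin{itemize}
\item[(H1)] $G-\omega$ is Fredholm of index $0$ for all $\omega\in\mathbb D$.
\item[(H2)] The interval $[\lambda_0-\delta,\lambda_0+\delta]$ does not meet the essential spectrum of $\tilde G$, and its endpoints have distance at least $d>0$ from $\sigma(\tilde G)$.
\item[(H3)] Every response satisfies $\|\E U\|\le\varepsilon\|\Pi U\|$.
\item[(H4)] There are $c,C>0$ and, for each response, a number $\D\ge0$, such that
\[
\Im\langle\Pi U,\Pi W\rangle+c\,\D\le C\,\Im\omega\,\|\Pi U\|^2 .
\]
\item[(H5)] If a sequence of responses has $\Im\omega_j\to0$, $k_j:=\|\Pi U_j\|\to\infty$ and $\D_j/k_j^2\to0$, then $\E U_j/k_j\to0$ strongly and $\Pi U_j/k_j\to0$ weakly.
\end{itemize}
Hypothesis (H4) is an energy balance, and (H5) says that no oscillation escapes the dissipation $\D$.

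\begin{theorem}\label{th:abs}
If {\rm (H1)--(H5)} hold with $\varepsilon<p^2d/16$, then $G$ has an eigenvalue in $\mathbb D$.
\end{theorem}

\begin{proof}
Suppose it has none. By (H1), $U(\omega)=(G-\omega)^{-1}W$ is holomorphic in a neighborhood of $\mathbb D$. Set
\[
f(\omega)=\langle\Pi U(\omega),\Pi W\rangle,\qquad \tilde f(\omega)=\langle(\tilde G-\omega)^{-1}\Pi W,\Pi W\rangle .
\]
We have
\begin{equation}\label{tr}
(\tilde G-\omega)\Pi U=\Pi W+\E U .
\end{equation}
Therefore, by (H3), whenever ${\rm dist}(\omega,\sigma(\tilde G))\ge\eta>2\varepsilon$,
\begin{equation}\label{cmp}
\|\Pi U\|\le2/\eta,\qquad |f-\tilde f|\le2\varepsilon/\eta^2 .
\end{equation}
The distance from a real point to the circle $|\omega-\lambda_0|=\delta$ is attained at one of the points $\lambda_0\pm\delta$. Hence (H2) and \eqref{cmp} give $|f|\le2/d$ on the circular part of $\partial\mathbb D$.

Next let $\omega_j\in\mathbb D$ tend to a real number $x$. We claim that $k_j=\|\Pi U(\omega_j)\|$ is bounded. Otherwise $k_j\to\infty$ along a subsequence, and (H4) gives $c\,\D_j\le k_j+C\Im\omega_j\,k_j^2=o(k_j^2)$. By (H5) and \eqref{tr}, the unit vectors $v_j=\Pi U(\omega_j)/k_j$ tend weakly to zero and satisfy $(\tilde G-x)v_j\to0$. By Weyl's criterion $x$ lies in the essential spectrum, contrary to (H2). The claim and (H4) now yield $\limsup\Im f(\omega_j)\le0$.

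By the maximum principle, $\Im f\le2/d$ in $\mathbb D$. Take $\omega=\lambda_0+i\eta$ with $\eta=pd/4$. This point is in $\mathbb D$, since $p\le1$ and $d\le\delta$. The spectral theorem gives $\Im\tilde f(\omega)\ge p/\eta=4/d$. By \eqref{cmp},
\[
\Im f(\omega)\ge\frac4d-\frac{32\,\varepsilon}{p^2d^2}>\frac2d\,,
\]
which is a contradiction.
\end{proof}

\section{\large Properties of the Dissipation at the Horizon}

We return to the Proca equation. Our aim is to define $\D$, and to show that it controls the field on any fixed bounded region.

From now on $m$ is large, and the constants $c,C>0$ and $\theta\in(0,1)$ do not depend on $m$, $\omega$ or $U$. We call $(U,\omega)$ an \emph{inner solution} if $U\in{\sf D}(G)$,
\begin{equation}\label{inner}
\mu/2\le\Re\omega\le\mu,\qquad 0<\Im\omega\le1/m,\qquad (G-\omega)U=0\ \text{ in }\Sigma\setminus\{r\ge\sqrt m\}.
\end{equation}
Let $\rho_0>0$ be small, depending only on $g$ and $\mu$. Let $\chi_0=\chi_0(\rho)$ be smooth and non-decreasing, equal to $0$ for $\rho\le\rho_0$ and to $1$ for $\rho\ge2\rho_0$. Put $\Sigma_0=\{\rho_0<\rho<2\rho_0\}$ and
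\[
\D:=\int N\,T(K,\nabla\chi_0)\,dv,\qquad \F:=\int N\,T(\partial_t,\nabla\chi_0)\,dv .
\]
These are the fluxes toward the hole of the co-rotating energy and of the energy measured at infinity. Both are bounded by $C\|U\|_{\Sigma_0}^2$. We write $\nu=\partial_\rho$, and $S_\rho$ for the level sets of $\rho$.

The first lemma expresses superradiance: up to a small error, the two fluxes have opposite signs.

\begin{lemma}\label{le:flux}
Every inner solution satisfies
\begin{gather}
0\le\int_{S_\rho}N\,T(K,\nu)\,dS\le\D\qquad(0<\rho\le\rho_0),\label{mono}\\
\Big|\F+\frac{\Re\omega}{m\Omega_H-\Re\omega}\,\D\Big|\le C\,\Im\omega\,\|U\|^2_{\Sigma_0}.\label{super}
\end{gather}
\end{lemma}

\begin{proof}
If the normal and spatial parts of $Y$ are $O(\rho)$, then \eqref{id} remains valid when $\chi=1$ near $\partial\Sigma$. Indeed, an additional cut-off at $\rho\approx\epsilon$ produces an error of at most $C\|U\|^2_{\{\epsilon<\rho<2\epsilon\}}$, which tends to zero. This applies to $K=Nn+(\Omega_H-\Omega)\Phi$, which is future timelike for $\rho\le2\rho_0$. Hence
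\[
\int_{S_{\rho_1}}N\,T(K,\nu)\,dS=2\Im\omega\int_{\{\rho<\rho_1\}}T(n,K)\,dv
\]
is non-negative and non-decreasing in $\rho_1\le2\rho_0$. Since $\D$ is an average of this function over $[\rho_0,2\rho_0]$, we get \eqref{mono}.

Let $(Y,\lambda)$ be either $(\partial_t,\omega)$ or $(K,\omega-m\Omega_H)$. Then $L_Y\bA=-i\lambda\bA$, that is, $Y^b\bF_{bc}=-i\lambda\bA_c-\nabla_c(\bA(Y))$. The vector $Z^c=\bF^{ac}\nabla_a\chi_0$ has divergence $-\mu^2\bA(\nabla\chi_0)$. As $Y\chi_0=0$, it follows that
\[
T(Y,\nabla\chi_0)=\Re\big(i\bar\lambda\,Z^c\overline{\bA}_c\big)-\Re\nabla_c\big(Z^c\,\overline{\bA(Y)}\big).
\]
We integrate against $N\,dv$. Only the time derivative survives in the last term, and it contributes $O(\Im\omega\|U\|_{\Sigma_0}^2)$. With $I=\int NZ^c\overline{\bA}_c\,dv$ we obtain
\[
\int N\,T(Y,\nabla\chi_0)\,dv=-\Re\lambda\,\Im I+O(\Im\omega\|U\|_{\Sigma_0}^2).
\]
Eliminating $\Im I$ between the two cases proves \eqref{super}.
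\end{proof}

Next we use the red-shift effect to show that, close to the horizon, almost all the energy moves inward.

\begin{lemma}\label{le:red}
For every inner solution and every $\rho_1\in(0,\rho_0]$,
\[
\|U\|^2_{\{\rho_1/100<\rho<\rho_1\}}\le C\big(\D+\rho_1\|U\|_{\Sigma_0}^2\big).
\]
\end{lemma}

\begin{proof}
Let $\ell=n-\nu$ be the ingoing null vector, and set $\rr=T(n,\ell)\ge0$. Since $T(K,\nu)=N(|U|^2-\rr+O(\rho)|U|^2)$, \eqref{mono} gives
\begin{equation}\label{sph}
\int_{S_\rho}\rho^2|U|^2dS\le C\D+C\rho^2\int_{S_\rho}\rr\,dS\qquad(\rho\le\rho_0).
\end{equation}
It is therefore enough to prove
\begin{equation}\label{rad}
\int_{\{\rho<\rho_0\}}\rr\,dv\le C\|U\|^2_{\Sigma_0},
\end{equation}
and then to integrate \eqref{sph} against $d\rho/\rho$.

At each point, $\rr$ is a non-negative Hermitian form in $U$. It vanishes exactly when $\bA$ is a multiple of $\ell^\flat$ and $\bF=\ell^\flat\wedge\alpha$ with $\alpha$ tangent to $S_\rho$. In that case $T=|U|^2\ell^\flat\otimes\ell^\flat$. Let $Z_1,Z_2$ have bounded components in an orthonormal frame $(n,\nu,e_1,e_2)$, with $Z_2\perp\ell$. Then the form $T(Z_1,Z_2)$ vanishes on the kernel of $\rr$, and so
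\begin{equation}\label{null}
|T(Z_1,Z_2)|\le C|U|\sqrt\rr .
\end{equation}

By (A2), the second fundamental form of the slices is $O(|\Phi||d\Omega|/N)=O(1)$. Moreover, $\nabla_nn=\nabla N/N=\nu/\rho+O(1)$ and $[n,\nu]=n/\rho+O(1)$. Thus $\nabla_n\ell=-\ell/\rho+O(1)$, while the derivatives of $\ell$ along $\nu,e_1,e_2$ are $O(1)$. All these remainders are orthogonal to $\ell$, because $\ell$ is null. By \eqref{null},
\[
T^{ab}\nabla_a\ell_b=\rr/\rho+O(|U|\sqrt\rr).
\]
Take $Y=y\ell$ with $y=\rho/(\rho+\epsilon)$. The dominant energy condition gives $|T(\nu,\ell)|\le\rr$, and $y/\rho-y'=\rho/(\rho+\epsilon)^2$. Hence
\[
T^{ab}\nabla_aY_b\ge\frac{\rho\,\rr}{(\rho+\epsilon)^2}-\frac{C\rho}{\rho+\epsilon}|U|\sqrt\rr\ge\frac{\rho\,\rr}{2(\rho+\epsilon)^2}-C\rho|U|^2 .
\]
Since $Y=O(\rho)$ for fixed $\epsilon$, we may use \eqref{id} with $\chi=1-\chi_0$. Its first term is non-negative. Letting $\epsilon\to0$, we find
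\[
\int_{\{\rho<\rho_0\}}\rr\,dv\le C\int_{\{\rho<\rho_0\}}\rho^2|U|^2dv+C(\rho_0)\|U\|_{\Sigma_0}^2<\infty .
\]
The constant $C$, here and in \eqref{sph}, is independent of $\rho_0$. We insert \eqref{sph} and take $\rho_0$ small to obtain \eqref{rad}.
\end{proof}

We now carry the smallness of $\D$ from the horizon to a fixed shell. Set $s=-\log\rho$, $s_0=-\log\rho_0$ and $\Sigma_1=\{s_0+3<s<s_0+4\}$.

\begin{lemma}\label{le:car}
Every inner solution satisfies $\|U\|_{\Sigma_1}\le C\,\D^{\theta/2}\|U\|_{\Sigma_0}^{1-\theta}$.
\end{lemma}

\begin{proof}
In this proof, the differential operators, pointwise norms and integrals refer to the metric $\hat\gamma=\rho^{-2}\gamma$ on $\{s>s_0\}$. It has the form $ds^2+h_s$, and its curvature is bounded. Also, ${\rm Hess}\,s=h_s+O(\rho)$, and $H:=\hat\Delta s$ is bounded together with its gradient. A prime denotes the covariant derivative along $\partial_s$.

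\emph{Step 1: a second-order inequality.} Put
\[
V=(u,a,e,b):=(\rho N\phi,\,NA,\,NE,\,NB),\qquad \xi:=\frac\rho N(\omega-m\Omega),
\]
where $a,e,b$ are regarded as one-forms. Then $\int_S|V|^2$ is comparable to $\|U\|_S^2$, and $|d\xi|\le Cm\rho$. We denote by $\mathcal OV$ any term $\rho\mathcal BV$, where $\mathcal B$ is of order zero, independent of $m$ and $\omega$, and bounded together with its covariant derivative. On one-forms we have $\widehat\curl=\rho\curl_\gamma$ and $\widehat\diver\,\alpha=\rho^3\diver_\gamma(\alpha/\rho)$. Let $d_s=d+ds\wedge$, with formal adjoint $d_s^*$. Equations \eqref{ev}--\eqref{lie} become
\begin{align*}
\widehat\curl\,e&=-i\xi b+\mathcal OV, & \widehat\curl\,b&=i\xi e+\mathcal OV, & \widehat\diver\,e,\ \widehat\diver\,b&=\mathcal OV,\\
d_su&=-i\xi a+\mathcal OV, & d_s^*a&=i\xi u, & d_sa&=\mathcal OV .
\end{align*}
Apply the Hodge Laplacian to $e,b$, and the Witten Laplacian $d_sd_s^*+d_s^*d_s$ to $u,a$. Both differ from $\nabla^*\nabla=:-\hat\Delta$ by bounded terms of order zero. With $q=(\Re\xi)^2$ we have $\xi^2-q=O(1)$ by \eqref{inner}. Therefore
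\begin{equation}\label{second}
|(\hat\Delta+q)V|\le C(1+m\rho)|V|+C\rho|\nabla V|,\qquad cm^2\le q\le Cm^2,\qquad |q'|\le C\rho\,m^2,
\end{equation}
with constants independent of $\rho_0$. An integration by parts with a cut-off in $s$, followed by Lemma \ref{le:red}, gives for $s_1\ge s_0$
\begin{equation}\label{cacc}
\int_{\{s_1+1<s<s_1+2\}}\big(|\nabla V|^2+|V|^2\big)\le Cm^2\int_{\{s_1<s<s_1+3\}}|V|^2\le Cm^2\big(\D+e^{-s_1}\|U\|_{\Sigma_0}^2\big).
\end{equation}

\emph{Step 2: a Carleman estimate.} Let $w=e^{s/2}$ and $\Theta=-\tau e^{-s/8}$, with $\tau\ge0$. We claim that, for $Z$ compactly supported in $\{s>s_0\}$,
\begin{equation}\label{carl}
\int we^{2\Theta}\big(|\nabla Z|^2+m^2|Z|^2\big)\le C\int we^{2\Theta}|(\hat\Delta+q)Z|^2,
\end{equation}
where $C$ is independent of $\tau$ and $\rho_0$. Put $v=e^\Theta Z$ and $Dv=v'+\frac12Hv$, and let $\nabla_{\!T}$ be the covariant derivative along the level sets of $s$. Then
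\[
e^\Theta(\hat\Delta+q)Z=D^2v-\nabla_{\!T}^*\nabla_{\!T}v-2\Theta'Dv+(q+\Theta'^2-\Theta'')v+O(|v|).
\]
We pair this with $-2wDv$, take real parts and integrate. The operator $D$ is formally skew-adjoint, and
\[
(|\nabla_{\!T}v|^2)'=2\Re\langle\nabla_{\!T}v,\nabla_{\!T}v'\rangle-(2+O(\rho))|\nabla_{\!T}v|^2+O(|v||\nabla_{\!T}v|),
\]
the last term being due to the curvature. The result is thus
\begin{multline*}
\int(w'+4w\Theta')|Dv|^2+\big((2+O(\rho))w-w'\big)|\nabla_{\!T}v|^2+\big(w(q+\Theta'^2-\Theta'')\big)'|v|^2\\
+\int w\,O\big(|v|(|Dv|+|\nabla_{\!T}v|)\big).
\end{multline*}
Here $w'=w/2$, $\Theta'\ge0$, $(w\Theta'^2)'=w\Theta'^2/4$ and $(-w\Theta'')'\ge0$. Also $(wq)'\ge wq/4$ if $\rho_0$ is small. For large $m$, the expression above is therefore at least
\[
c\int w\big(|Dv|^2+|\nabla_{\!T}v|^2+(m^2+\Theta'^2)|v|^2\big).
\]
The Cauchy--Schwarz inequality now gives \eqref{carl}.

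\emph{Step 3: conclusion.} Let $s_1\ge s_0+4$. Take $Z=\chi(s)V$, where $\chi$ rises from $0$ to $1$ on $[s_0+1,s_0+2]$ and falls back to $0$ on $[s_1+1,s_1+2]$. For small $\rho_0$ and large $m$, the error terms in \eqref{second} are absorbed by the left side of \eqref{carl}. The terms with derivatives of $\chi$ are estimated by \eqref{cacc}. Since $\Theta$ is increasing and non-positive, we get
\[
\|U\|_{\Sigma_1}^2\le Ce^{-c\tau}\|U\|_{\Sigma_0}^2+Ce^{C\tau}\big(e^{s_1/2}\D+e^{-s_1/2}\|U\|_{\Sigma_0}^2\big).
\]
If $\D=0$, let $s_1\to\infty$ and then $\tau\to\infty$. Otherwise put $\kappa=\D/\|U\|_{\Sigma_0}^2$. If $\kappa\le e^{-s_0-4}$, the choice $e^{-s_1}=\kappa$, $e^{(c+C)\tau}=\kappa^{-1/2}$ proves the lemma. For larger $\kappa$ it follows directly from Lemma \ref{le:red}.
\end{proof}

Away from the horizon we use the classical propagation of smallness \cite{LR,LL}, in the following form. Let $L$ be a second-order elliptic operator with smooth coefficients and real scalar principal part, defined near the closure of a bounded connected open set $O'$. Let $O\subset O'$ be open and non-empty, and let $S\subset O'$ be compact. Then every smooth solution of $|Lv|\le C_0(|\nabla v|+|v|)$ in $O'$ satisfies
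\begin{equation}\label{three}
\|v\|_{L^2(S)}\le C\|v\|^{\theta}_{L^2(O)}\|v\|_{L^2(O')}^{1-\theta},
\end{equation}
with $C$ and $\theta$ depending only on $L$, $C_0$ and the sets. The function $v$ may be vector valued, since the underlying local Carleman estimate applies to each component.

\begin{lemma}\label{le:int}
Let $O,S\subset O'\Subset\Sigma$ be as above. If $e^{-i\omega t}U$ solves \eqref{ev}--\eqref{con} in $O'$, with $L_\Phi U=imU$ and $|\omega|\le2\mu$, then $\|U\|_S\le e^{Cm}\|U\|_O^\theta\|U\|_{O'}^{1-\theta}$.
\end{lemma}

\begin{proof}
Put $\zeta=(\omega-m\Omega)/N$. Up to terms of order zero with fixed smooth coefficients, the equations read
\[
d\phi=-i\zeta A,\quad \diver A=-i\zeta\phi,\quad \curl E=-i\zeta B,\quad \curl B=i\zeta E,
\]
and $\curl A$, $\diver E$, $\diver B$ vanish. Hence $|\Delta_\gamma U+m^2\Omega^2N^{-2}U|\le C(|\nabla U|+m|U|)$. We add two variables and put $v=e^{m(x_4+ix_5)}U$ on $O'\times(-2,2)^2$. Then
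\[
\big|\big(\Delta_\gamma+(1+\Omega^2N^{-2})\partial_4^2+\partial_5^2\big)v\big|\le C|\nabla v| ,
\]
and this inequality does not involve $m$. It remains to apply \eqref{three}.
\end{proof}

We collect the outcome of this section. For $L>R_0$ write $\Sigma(L)=\{\rho>\rho_0\}\setminus\{r\ge L\}$.

\begin{proposition}\label{pr:obs}
Fix $R>R_0$. For large $m$, every inner solution satisfies
\[
\|U\|_{\Sigma(5R)}\le e^{Cm}\,\D^{\theta/2}\,\|U\|_{\Sigma(6R)}^{1-\theta}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{le:int} with $O=\Sigma_1$, $S=\overline{\Sigma(5R)}$ and $O'=\{\rho>\rho_0/100\}\setminus\{r\ge6R\}$. Lemma \ref{le:red} gives $\|U\|_{O'}\le C\|U\|_{\Sigma(6R)}$, and Lemma \ref{le:car} bounds $\|U\|_O$.
\end{proof}

\section{\large On the Spectrum of the Reference Operator $\tilde G$}

The reference operator is obtained by removing the black hole and keeping its far field. Let $R\ge2R_0$, and let $\chi_R=\chi(r/R)$ be a smooth cut-off with values in $[0,1]$, equal to $0$ for $r\le R/2$ and to $1$ for $r\ge R$. Let $\tilde g$ be the metric \eqref{g} on $\R\times\R^3$ with
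\[
\tilde N=1+\chi_R(N-1),\qquad\tilde\gamma_{ij}=\delta_{ij}+\chi_R(\gamma_{ij}-\delta_{ij}),\qquad\tilde\Omega=\chi_R\Omega .
\]
Define $\tilde X_m$, $\tilde G$ and $\tilde{\mathcal C}$ as in Section 1. For large $R$ the field $\partial_t$ is uniformly timelike. We give $\tilde X_m$ the equivalent Hilbert norm
\[
\|U\|_*^2=\int T(n,\partial_t)\,dv ,
\]
computed with $\tilde g$. This norm is conserved, by \eqref{id}. Hence $\tilde G$ is self-adjoint.

Let $G_0$ and $\mathcal C_0$ be the corresponding expressions in Minkowski space, and $\|\cdot\|_0$ the Minkowski energy norm. In this section and the next, $\partial$ denotes the gradient of Cartesian components. Every $U\in H^1(\R^3)$, whether or not it obeys the constraints, satisfies
\begin{equation}\label{flat}
\|G_0U\|_0^2+\tfrac12\|\mathcal C_0U\|_{L^2}^2=\|\partial U\|_0^2+\mu^2\|U\|_0^2 .
\end{equation}
Indeed, twice the left side is the integral of
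\[
\mu^2|\diver A|^2+\mu^2|d\phi+E|^2+|\curl B+\mu^2A|^2+|\curl E|^2+\mu^2|B-\curl A|^2+|\diver E+\mu^2\phi|^2+|\diver B|^2,
\]
and the mixed terms cancel after an integration by parts.

The coefficients of $\tilde G-G_0$, of $\tilde{\mathcal C}-\mathcal C_0$ and of the difference of the two energy densities are at most $C/(R+r)$, with $C$ independent of $R$ and $m$. We now fix $R\geq1$ so large that the resulting gradient terms in \eqref{flat} can be absorbed. This gives
\begin{align}
\|\partial U\|_0&\le C\big(\|\tilde GU\|_0+\|\tilde{\mathcal C}U\|_{L^2}+\|U\|_0\big), && U\in H^1(\R^3),\label{ell}\\
\tfrac12\|\partial U\|_0^2+\mu^2\|U\|_*^2&\le\|\tilde GU\|_*^2+C\|r^{-1/2}U\|_0^2, && U\in{\sf D}(\tilde G).\label{coul}
\end{align}
The second inequality is proved on the core and extended by closure.

\begin{lemma}\label{le:count}
For $0<\epsilon<\mu$, the spectral subspace of $\tilde G$ for $[-\mu+\epsilon,\mu-\epsilon]$ has dimension at most $C\epsilon^{-3/2}$.
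\end{lemma}

\begin{proof}
On this subspace \eqref{coul} gives $\frac12\|\partial U\|_0^2-C\|r^{-1/2}U\|^2_0\le-c\,\epsilon\|U\|_0^2$. By the min--max principle, the dimension is at most ten times the number of eigenvalues of $-\frac12\Delta-C/r$ in $(-\infty,-c\epsilon]$. These eigenvalues are $-C^2/(2j^2)$, $j\ge1$, with multiplicity $j^2$.
\end{proof}

The next lemma constructs a field concentrated on a circular Kepler orbit. Set
\[
r_m=\frac{m^2}{M\mu^2},\qquad\lambda_m=\mu-\frac{M^2\mu^3}{2m^2}.
\]

\begin{lemma}\label{le:quasi}
For large $m$ there is a smooth $W\in\tilde X_m$, supported in $\{r_m/2<r<2r_m\}$, with $\|W\|_*=1$ and $\|(\tilde G-\lambda_m)W\|_*\le Cm^{-3}$.
\end{lemma}

\begin{proof}
Let $(\varpi,\varphi,x^3)$ be cylindrical coordinates, fix $\beta\in C_0^\infty(\R^2)\setminus\{0\}$, and put
\[
u=e^{im\varphi}\beta\Big(\frac{\varpi-r_m}{m^{3/2}},\frac{x^3}{m^{3/2}}\Big).
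\]
The derivatives of $u$ of order $k$ are $O(m^{-k})$. Define
\[
A=u\,dx^3,\quad B=\curl A,\quad E=\frac{\curl(NB)+\mu^2NA}{i\lambda_m},\quad\phi=-\frac{\diver(NA)}{i\lambda_m}.
\]
The constraints \eqref{con} hold. We insert these fields into \eqref{ev}, with $\partial_t$ replaced by $-i\lambda_m$. The terms containing $\Omega$ are $O(m^{-5})$. Apart from them, the equations for $\phi$ and $E$ hold exactly. The error in the equation for $A$ is $(i\lambda_m)^{-1}$ times
\begin{multline*}
N\curl(N\curl A)-d\big(N\diver(NA)\big)+(\mu^2N^2-\lambda_m^2)A\\
=\Big(\frac{m^2}{\varpi^2}-\frac{2M\mu^2}r+\mu^2-\lambda_m^2\Big)A+O(m^{-3}),
\end{multline*}
where we used (A3). The function $m^2/\varpi^2-2M\mu^2/r$ is critical at $(\varpi,x^3)=(r_m,0)$, with value $-M^2\mu^4/m^2=\lambda_m^2-\mu^2+O(m^{-4})$. Its Hessian is $O(m^{-6})$ nearby. The error is therefore $O(m^{-3})$ on the support of $u$. The same holds for its curl, which is the error in the equation for $B$. Since the volume of the support is comparable to $\|u\|^2_{L^2}$, normalization completes the proof.
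\end{proof}

\begin{proposition}\label{pr:spec}
For large $m$, the operator $\tilde G$ has an eigenvalue $\lambda_0=\lambda_m+O(m^{-3})$ such that the projection of $W$ onto its eigenspace has squared norm $p\ge cm^{-3}$. Moreover, for every $\delta_0\in(0,m^{-3}]$ there is $\delta\in[\delta_0/2,\delta_0]$ for which {\rm (H2)} holds with $d=c\,\delta_0m^{-3}$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:count}, the spectrum of $\tilde G$ in $[0,\mu-M^2\mu^3/(4m^2)]$ consists of at most $Cm^3$ eigenvalues, counted with multiplicity. By Lemma \ref{le:quasi}, the spectral measure of $W$ gives mass at least $3/4$ to an interval of length $O(m^{-3})$ centered at $\lambda_m$. One eigenvalue in this interval thus carries mass at least $cm^{-3}$. Finally, the values of $\delta$ for which $\lambda_0+\delta$ or $\lambda_0-\delta$ is within distance $d$ of the spectrum form a set of measure at most $Cm^3d$ in $[\delta_0/2,\delta_0]$. This is less than $\delta_0/2$ if $c$ is small.
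\end{proof}

\section{\large Properties of the Centrifugal Barrier}

We now show that, for frequencies very close to the real axis, an inner solution is smaller than any exponential in $m$ near the hole. Write $P(a,b)=\{a<r<b\}$ and $L=m^{1/4}$.

\begin{lemma}\label{le:bar}
For large $m$, every inner solution satisfies
\begin{align}
\|\partial U\|_{P(2R,3R)}&\le C\|U\|_{P(R,4R)},\label{b0}\\
\|U\|_{P(2R,L)}&\le\|U\|_{P(R,2R)}+\|U\|_{P(L,2L)},\label{b1}\\
\|U\|_{P(L,2L)}&\le m^{-cm}\|U\|_{P(R,\infty)}.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi=\psi(r)$ be Lipschitz and supported in $[R,\sqrt m]$. There $g=\tilde g$, so \eqref{ell} gives
\[
\|\partial(\psi U)\|_0\le C\|(|\psi|+|\psi'|)U\|_0 .
\]
This implies \eqref{b0}. Since $L_\Phi U=imU$, the Cartesian components satisfy $|\partial_\varphi U|\ge(m-1)|U|$ in the Euclidean norm. Hence $\|\partial(\psi U)\|_0\ge(m-1)\|r^{-1}\psi U\|_0$. On the support of $\psi$ we have $m/r\ge\sqrt m$, so the term with $|\psi|$ can be absorbed:
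\begin{equation}\label{agmon}
m\|r^{-1}\psi U\|\le C_0\|\psi'U\| .
\end{equation}
To get \eqref{b1}, take $\psi=1$ on $[2R,L]$, supported in $[R,2L]$, with $|\psi'|\le1$.

For \eqref{b2}, let $k=m/(2C_0)$ and $\psi=\chi\,e^{-k|\log(r/L)|}$. Here $\chi=1$ on $[2R,\sqrt m/2]$, $\chi$ is supported in $[R,\sqrt m]$, and $|\chi'|\le1$. The derivative of the exponential is absorbed by the left side of \eqref{agmon}. The exponential is at most $(2R/L)^k$ on the support of $\chi'$, and at least $2^{-k}$ on $[L,2L]$. Thus $\|U\|_{P(L,2L)}\le C(4R/L)^k\|U\|_{P(R,\infty)}$, which gives \eqref{b2}.
\end{proof}

\begin{proposition}\label{pr:small}
There are $c_1,C_1>0$ such that, for large $m$, every inner solution with $\Im\omega\le e^{-C_1m}$ satisfies
\[
\|U\|_{\Sigma(6R)}\le m^{-c_1m}\|U\|_{P(3R,\infty)} .
\]
\end{proposition}

\begin{proof}
Put $y=\|U\|_{\Sigma(L)}$ and $z=\|U\|_{P(L,2L)}$. We use \eqref{id} with $Y=\partial_t$ and with $\chi$ equal to $\chi_0$, cut off between $r=L$ and $r=2L$. This gives $|\F|\le C(\Im\omega\,y^2+z^2)$. By \eqref{super},
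\[
\D\le Cm\,(\Im\omega\,y^2+z^2).
\]
On the other hand, \eqref{b1}, Proposition \ref{pr:obs} and Young's inequality yield
\[
y\le2\|U\|_{\Sigma(5R)}+z\le2e^{Cm}\D^{\theta/2}y^{1-\theta}+z\le\tfrac12y+e^{C'm}\D^{1/2}+z .
\]
Combining the two, we find $y\le e^{C''m}(\sqrt{\Im\omega}\,y+z)$. If $C_1>2C''$, the first term on the right is absorbed. Then, by \eqref{b2},
\[
y\le2e^{C''m}m^{-cm}\big(y+\|U\|_{P(3R,\infty)}\big).
\]
The assertion follows with $c_1=c/2$.
\end{proof}

\section{\large Instability Properties}

The results of Sections 3--5 allow us to apply Theorem \ref{th:abs} to the Proca equation.

\begin{theorem}[Existence of growing modes]\label{th:main}
Let $g$ satisfy {\rm (A1)--(A3)}, with $\Phi$ oriented so that $\Omega_H>0$, and let $\mu>0$. There are $m_0,c>0$ with the following property. For every integer $m\ge m_0$, equation \eqref{proca} has a smooth, non-zero solution on $\mathcal M$, of finite energy, such that
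\[
L_{\partial_t}\bA=-i\omega_m\bA,\qquad L_\Phi\bA=im\bA,
\]
where
\[
\Re\omega_m=\mu-\frac{M^2\mu^3}{2m^2}+O(m^{-3}),\qquad0<\Im\omega_m\le m^{-cm}.
\]
\end{theorem}

\begin{proof}
Let $\chi_1(r)$ be smooth, equal to $0$ for $r\le2R$ and to $1$ for $r\ge3R$. Define
\[
\Pi U=\big(\chi_1\phi-\mu^{-2}\nabla\chi_1\cdot E,\ \ \chi_1A,\ \ \chi_1E,\ \ \chi_1B+\nabla\chi_1\times A\big).
\]
This map preserves the constraints, takes the core of $G$ into that of $\tilde G$, and is bounded from $X_m$ to $\tilde X_m$. The operator $\E=\tilde G\Pi-\Pi G$ has order at most one. Its coefficients are independent of $m$ and supported in $\{2R\le r\le3R\}$. By Lemma \ref{le:fred} and closure, $\Pi\,{\sf D}(G)\subset{\sf D}(\tilde G)$.

The field $W$ of Lemma \ref{le:quasi} may also be regarded as an element of $X_m$, and then $\Pi W=W$. Take $\lambda_0,p,\delta,d$ from Proposition \ref{pr:spec}, with $\delta_0=m^{-c_1m/2}$. For large $m$, every response is an inner solution with $\Im\omega\le e^{-C_1m}$. Hypotheses (H1) and (H2) hold by Lemma \ref{le:fred} and Proposition \ref{pr:spec}. We check the other three.

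\emph{Hypothesis} (H3). Since $\Pi U=U$ for $r\ge3R$, Proposition \ref{pr:small} and \eqref{b0} give
\begin{equation}\label{fin}
\|U\|_{\{\rho>\rho_0\}}\le C\|\Pi U\|_*,\qquad\|\E U\|_*\le C\|U\|_{\Sigma(5R)}\le Cm^{-c_1m}\|\Pi U\|_* .
\end{equation}
Thus (H3) holds with $\varepsilon=Cm^{-c_1m}$. As $p^2d\ge c\,m^{-9}m^{-c_1m/2}$, we have $\varepsilon<p^2d/16$ for large $m$. From now on $m$ is fixed.

\emph{Hypothesis} (H4). Let $[\cdot,\cdot]$ be the bounded Hermitian form on $X_m$ with $[U,U]=\int\chi_0T(n,\partial_t)\,dv$. Identity \eqref{id} with $Y=\partial_t$ and $\chi=\chi_0$ reads $2\Im[GU,U]+\F=0$. It holds on the core, and hence on ${\sf D}(G)$. For a response, $GU=\omega U+W$ and $[U,W]=\langle\Pi U,\Pi W\rangle_*$. Therefore
\[
2\Im\langle\Pi U,\Pi W\rangle_*=\F+2\Im\omega\,[U,U].
\]
By \eqref{mono}, $\D\ge0$. Using \eqref{super} and \eqref{fin}, we conclude that
\[
\Im\langle\Pi U,\Pi W\rangle_*+\frac{\mu}{4m\Omega_H}\,\D\le C\,\Im\omega\,\|\Pi U\|_*^2 .
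\]

\emph{Hypothesis} (H5). Let $U_j,k_j$ be as in (H5). By \eqref{fin}, the fields $U_j/k_j$ have bounded energy in $\{\rho>\rho_0\}$. By Proposition \ref{pr:obs}, they tend to zero in $\Sigma(5R)$, and so $\E U_j/k_j\to0$ by \eqref{fin}. Let $V$ be a weak limit of a subsequence in $P(R,\infty)$. We may assume that $\omega_j$ converges to a real number $x$. Since $W/k_j\to0$, the field $e^{-ixt}V$ solves \eqref{ev}--\eqref{con} in $P(R,\infty)$, and it is smooth by ellipticity. It vanishes in $P(R,5R)$, hence identically, by Lemma \ref{le:int}. Thus $\Pi U_j/k_j\to0$ weakly.

Theorem \ref{th:abs} now provides an eigenvalue $\omega_m$ of $G$ with $\Im\omega_m>0$ and $|\omega_m-\lambda_0|\le m^{-c_1m/2}$. The corresponding eigenvector gives the required solution.
\end{proof}

The instability is also triggered by data that vanish near the horizon, and it is visible in a bounded region.

\begin{corollary}\label{cor}
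Under the assumptions of Theorem \ref{th:main}, let $m\ge m_0$ and $\sigma=\Im\omega_m$. There are smooth data with compact support in $\Sigma$, and a compact set $S\subset\Sigma$, such that the solution satisfies
\[
\inf_{t\ge0}e^{-\sigma t}\|U(t)\|>0,\qquad\limsup_{t\to\infty}e^{-\sigma t}\|U(t)\|_S>0 .
\]
In particular, for a Kerr--Newman black hole with $a^2+Q^2<M^2$ and any $\mu>0$, all finite-energy solutions of \eqref{proca} have bounded energy if and only if $a=0$.
\end{corollary}

\begin{proof}
By Lemma \ref{le:fred}, the Riesz projection $\mathcal P$ of $G$ at $\omega_m$ is bounded, non-zero and of finite rank. By density, there are smooth, compactly supported data with $\mathcal PU(0)\ne0$. Then $e^{i\omega_mt}\mathcal PU(t)$ is a polynomial in $t$ without real zeros, which proves the first inequality.

By \eqref{en}, $\frac d{dt}\|U\|^2\le\sigma\|U\|^2+C\|U\|_S^2$ for a suitable compact set $S$. If $\|U(t)\|_S=o(e^{\sigma t})$, Gronwall's lemma would give $\|U(t)\|=o(e^{\sigma t})$, which we have just excluded.

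Finally, a subextremal Kerr--Newman metric with $a\ne0$ satisfies (A1)--(A3). If $a=0$, then $\Omega\equiv0$ and the energy is conserved, by \eqref{en}.
\end{proof}

\begin{remark}
Only two features of the geometry drive the instability: the rotation of the horizon and the attraction $-M/r$ at large distance. Between the two, $N$, $\Omega$ and $\gamma$ are arbitrary, so there may be further ergoregions or stably trapped light rays. Consequently, no modification of Kerr within the class {\rm (A1)--(A3)} can remove the instability. The assumption $\mu>0$ is essential, since the Maxwell field on Kerr has no growing modes \cite{Wh}.
\end{remark}

\begin{remark}
Theorem \ref{th:main} concerns large $m$ and gives no explicit lower bound on the growth rate. It does not describe the modes with small $m$, which are numerically the fastest \cite{Do}. Degenerate horizons are not covered, because Section 3 relies on the simple zero of $N$.
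\end{remark}

\begin{thebibliography}{99}\small
\bibitem{BLT} M. Baryakhtar, R. Lasenby and M. Teo, Black hole superradiance signatures of ultralight vectors, \emph{Phys. Rev. D} 96 (2017) 035019.
\bibitem{BCP} R. Brito, V. Cardoso and P. Pani, \emph{Superradiance: New Frontiers in Black Hole Physics}, Lecture Notes in Physics 971, Springer (2020).
\bibitem{Bu} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, \emph{Acta Math.} 180 (1998) 1--29.
\bibitem{CV} F. Cardoso and G. Vodev, Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II, \emph{Ann. Henri Poincar\'e} 3 (2002) 673--691.
\bibitem{DR} M. Dafermos and I. Rodnianski, The red-shift effect and radiation decay on black hole spacetimes, \emph{Comm. Pure Appl. Math.} 62 (2009) 859--919.
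\bibitem{DDR} T. Damour, N. Deruelle and R. Ruffini, On quantum resonances in stationary geometries, \emph{Lett. Nuovo Cimento} 15 (1976) 257--262.
\bibitem{De} S. Detweiler, Klein--Gordon equation and rotating black holes, \emph{Phys. Rev. D} 22 (1980) 2323.
\bibitem{Do} S. R. Dolan, Instability of the Proca field on Kerr spacetime, \emph{Phys. Rev. D} 98 (2018) 104006.
\bibitem{Dold} D. Dold, Unstable mode solutions to the Klein--Gordon equation in Kerr-anti-de Sitter spacetimes, \emph{Comm. Math. Phys.} 350 (2017) 639--697.
\bibitem{EP} W. E. East and F. Pretorius, Superradiant instability and backreaction of massive vector fields around Kerr black holes, \emph{Phys. Rev. Lett.} 119 (2017) 041101.
\bibitem{Fr} J. L. Friedman, Ergosphere instability, \emph{Comm. Math. Phys.} 63 (1978) 243--255.
\bibitem{FKKS} V. P. Frolov, P. Krtou\v s, D. Kubiz\v n\'ak and J. E. Santos, Massive vector fields in rotating black-hole spacetimes: separability and quasinormal modes, \emph{Phys. Rev. Lett.} 120 (2018) 231103.
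\bibitem{Fu} E. P. Furlani, Quantization of massive vector fields in curved space-time, \emph{J. Math. Phys.} 40 (1999) 2611--2626.
\bibitem{GM} G. P. Galdi and G. Mazzone, Nonlinear stability analysis of a spinning top with an interior liquid-filled cavity, arXiv preprint (2020).
\bibitem{GHIW} S. R. Green, S. Hollands, A. Ishibashi and R. M. Wald, Superradiant instabilities of asymptotically anti-de Sitter black holes, \emph{Class. Quantum Grav.} 33 (2016) 125022.
\bibitem{HS} B. Helffer and J. Sj\"ostrand, R\'esonances en limite semi-classique, \emph{M\'em. Soc. Math. France} 24--25 (1986).
\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer (1976).
\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995) 335--356.
\bibitem{LL} J. Le Rousseau and G. Lebeau, On Carleman estimates for elliptic and parabolic operators. Applications to unique continuation and control of parabolic equations, \emph{ESAIM Control Optim. Calc. Var.} 18 (2012) 712--747.
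\bibitem{Mo1} G. Moschidis, Superradiant instabilities for short-range non-negative potentials on Kerr spacetimes and applications, \emph{J. Funct. Anal.} 273 (2017) 2719--2813.
\bibitem{Mo2} G. Moschidis, A proof of Friedman's ergosphere instability for scalar waves, \emph{Comm. Math. Phys.} 358 (2018) 437--520.
\bibitem{Pa} P. Pani, V. Cardoso, L. Gualtieri, E. Berti and A. Ishibashi, Black hole bombs and photon mass bounds, \emph{Phys. Rev. Lett.} 109 (2012) 131102.
\bibitem{PV} O. Petersen and A. Vasy, Dual modes in Kerr spacetimes and the Whiting transform: Mode stability revisited, arXiv:2608.26034 (2026).
\bibitem{PT} W. H. Press and S. A. Teukolsky, Floating orbits, superradiant scattering and the black-hole bomb, \emph{Nature} 238 (1972) 211--212.
\bibitem{SS} M. Schambach and K. Sanders, The Proca field in curved spacetimes and its zero mass limit, \emph{Rep. Math. Phys.} 82 (2018) 203--239.
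\bibitem{SR} Y. Shlapentokh-Rothman, Exponentially growing finite energy solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes, \emph{Comm. Math. Phys.} 329 (2014) 859--891.
\bibitem{TZ} S.-H. Tang and M. Zworski, From quasimodes to resonances, \emph{Math. Res. Lett.} 5 (1998) 261--272.
\bibitem{Wh} B. F. Whiting, Mode stability of the Kerr black hole, \emph{J. Math. Phys.} 30 (1989) 1301--1305.
\bibitem{Ze} Ya. B. Zel'dovich, Generation of waves by a rotating body, \emph{JETP Lett.} 14 (1971) 180.
\bibitem{ZE} T. J. M. Zouros and D. M. Eardley, Instabilities of massive scalar perturbations of a rotating black hole, \emph{Ann. Physics} 118 (1979) 139--155.
\end{thebibliography}
\end{document}
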